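\documentclass[10pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\textbf{On long time dynamics of large 1D Schr\"odinger map flows\\ into surfaces of revolution}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Schr\"odinger map flows from $\R$ to surfaces of revolution with no smallness assumption on the data. (i) Under an explicit condition on the geodesic discs around the pole, every solution with Schwartz data converges to the pole at the sharp rate $t^{-1/2}$. It has modified scattering if the curvature at the pole is negative, and scatters if that curvature is zero. The condition holds on every quarter-pinched Cartan--Hadamard surface of revolution. (ii) If the condition holds only near the pole, the same is true below an explicit mass--energy threshold, however large the weighted norms are. (iii) If some disc around the pole violates the Euclidean isoperimetric inequality, there are Schwartz solutions which do not decay. For the targets in (i), this removes the smallness hypothesis from a theorem of Z.~Li.
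\end{abstract}

\section{Introduction}

Let $\mathcal N$ be an oriented Riemannian surface with complex structure $J$ and curvature $K$. The 1D Schr\"odinger map flow (SMF) is the equation
\begin{align}\label{smf}
u_t=J\nabla_x\partial_xu,\qquad u|_{t=0}=u_0,
\end{align}
for $u:\R\times\R\to\mathcal N$, where $\nabla$ is the connection of $u^*T\mathcal N$.

Global regularity for (\ref{smf}) is due to Chang--Shatah--Uhlenbeck \cite{csu} and, for general K\"ahler targets, to Rodnianski--Rubinstein--Staffilani \cite{rrs}. When $K$ is constant, the Hasimoto transform leads to the integrable cubic NLS, whose large solutions in the defocusing case were described by Deift--Zhou \cite{dz}. For variable curvature the long time behavior was studied by Li \cite{li}. His main theorem concerns an \emph{intrinsic vanishing point} $Q$, which amounts to $dK(Q)=0$; the basic example is a center of rotational symmetry. It gives $t^{-1/2}$ decay toward $Q$, with modified scattering if $K(Q)\ne0$ and scattering if $K(Q)=0$, for data which are small in $H^{3,1}\cap H^{n_*}$ with $n_*$ large.

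The related results known to us are also perturbative. Li--Wang--Zhao \cite{lwz} prove asymptotic stability of domain walls for a variant of (\ref{smf}). Ifrim--Tataru \cite{it3} obtain global dispersive bounds for small, non-localized solutions of defocusing quasilinear Schr\"odinger equations. Deift--Zhou \cite{dzp} treat the defocusing cubic NLS perturbed by a higher power with a small coefficient; see also \cite{clt}. Here we consider data of any size, and the curvature need not be close to a constant.

\begin{Definition}
A point $Q\in\mathcal N$ is a \emph{center of radius} $R\in(0,\infty]$ if geodesic polar coordinates at $Q$ are defined for $r<R$, and the metric there is $dr^2+g(r)^2d\theta^2$. We then put
\[
z=re^{i\theta},\qquad \mu(r)=\int_0^rg(s)\,ds,\qquad \beta=\frac{\mu g'}{g^2}.
\]
The center is \emph{repulsive} if
\begin{align}\label{rep}
\tfrac12\le\beta(r)\le\tfrac52\qquad\text{for }0<r<R.
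\end{align}
\end{Definition}

The disc of radius $r$ has area $2\pi\mu$, and (\ref{rep}) says that $\mu^{1/2}$ and $\mu^{-3/2}$ are convex. Since $\beta=\frac12-\frac18K(Q)r^2+O(r^4)$, a repulsive center has $K(Q)\le0$, and every center with $K(Q)<0$ is repulsive for some radius.

Our main result is the following.

\begin{Theorem}\label{main}
Let $Q$ be a repulsive center of radius $R$. Let $u_0$ take values in $\{r<R\}$, with coordinate $z_0\in\mathcal S(\R)$. If $R<\infty$, assume that
\begin{align}\label{thr}
\Big(\int_\R\mu(|z_0|)\,dx\Big)^{\frac12}\|\partial_xu_0\|_{L^2}<2\int_0^R\sqrt{\mu(r)}\,dr .
\end{align}
Then (\ref{smf}) has a unique global solution with Schwartz coordinate $z(t)$, and
\begin{align}\label{decay}
\|z(t)\|_{W^{1,\infty}}\lesssim\langle t\rangle^{-\frac12},\qquad t\ge0.
\end{align}
There is a continuous function $\psi$ with $\langle v\rangle\psi\in L^2\cap L^\infty$ such that, for $l=0,1$, $t\ge1$ and $v=x/2t$,
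\begin{align}\label{asy}
\partial_x^lz(t,x)=\frac{(iv)^l\psi(v)}{(2it)^{1/2}}\exp\Big(\frac{ix^2}{4t}+\frac i4K(Q)|v\psi(v)|^2\ln t\Big)+\mathbf R_l(t,x),
\end{align}
where $\|\mathbf R_l\|_{L^\infty_x}\lesssim_\epsilon t^{-\frac34+\epsilon}$ and $\|\mathbf R_l\|_{L^2_x}\lesssim_\epsilon t^{-\frac12+\epsilon}$ for every $\epsilon>0$. If $K(Q)=0$, then $\|z(t)-e^{it\Delta}z_\infty\|_{H^1}\to0$, where $\widehat{z_\infty}=\psi$.
\end{Theorem}

\begin{Corollary}\label{cor}
Let $\mathcal N=\R^2$ with a smooth metric $dr^2+g(r)^2d\theta^2$ and $K\le0$. Assume one of the following:

{\rm(a)} $-\frac{25}4a^2\le K\le-a^2$ for some $a>0$;

{\rm(b)} $K\ge-\frac85(g'/g)^2$, which holds in particular if $|K|$ is nonincreasing in $r$.

\noindent Then the conclusions of Theorem \ref{main} hold for every $z_0\in\mathcal S(\R)$.
\end{Corollary}

The lower bound in (\ref{rep}) means that the isoperimetric ratio $g^2/2\mu$, which equals $1$ at $r=0$, is nondecreasing. A hypothesis of this kind is necessary.

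\begin{Theorem}\label{sol}
Let $Q$ be a center of radius $R$, and suppose that $g^2<2\mu$ at some $r\in(0,R)$. Then there is a nonzero Schwartz solution for which $\|z(t)\|_{L^\infty}$ is constant in time. If $K(Q)>0$, there are such solutions with arbitrarily small $\|z_0\|_{H^1}$.
\end{Theorem}

\begin{remark}
At a center with $K(Q)\ne0$, all Schwartz data that are small in $H^1$ therefore disperse if and only if $K(Q)<0$. For data small in weighted spaces, as in \cite{li}, the sign of $K(Q)$ plays no such role.
\end{remark}

\begin{remark}
Conservation of mass gives $\|\psi\|_{L^2}^2=2\int\mu(|z_0|)dx$, so the rate (\ref{decay}) is sharp for every nonconstant solution. A holomorphic coordinate $\tilde z$ which is isometric at $Q$ equals $z+O(|z|^2)$ up to a rotation, and so has the same expansion. The logarithmic phase in \cite{li} has the opposite sign. Our sign corresponds to the local form $i\tilde z_t+\tilde z_{xx}=-(\ln h)_{\tilde z}\tilde z_x^2$ of (\ref{smf}) for the metric $h|d\tilde z|^2$.
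\end{remark}

\begin{remark}
We do not know whether the upper bound in (\ref{rep}), or the rotational symmetry, can be dropped on negatively curved targets. The upper bound is used only in Lemma \ref{mor}. Our constants depend on the solution, and we do not address the decay of second derivatives, which \cite{li} proves for small data.
\end{remark}

\subsection{Main ideas of Theorem \ref{main}}

In a parallel frame, $u_x$ is represented by a function $q$ which solves a cubic NLS with an additional nonlocal potential $B$. This potential has the same scaling as the cubic term, and it destroys the conservation of the NLS momentum and energy. We therefore begin with the map itself. Although (\ref{smf}) is not Galilean invariant, it has an exact interaction Morawetz identity, whose density is nonnegative precisely under (\ref{rep}), and an approximate pseudoconformal law. These are modeled on the NLS identities of \cite{cgt,pv} and \cite{gv}. They give $\|z\|_{L^\infty}\lesssim t^{-1/4}$. With this decay we prove pseudoconformal estimates of first and second order for $q$.

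Those estimates are supercritical and give only $\|q\|_{L^\infty}\lesssim t^{-2/5}$. To go further we follow the Zakharov--Shabat scattering matrix $S$ of $q(t)$, as in \cite{dzp}. In place of a small parameter we use a nonlinear Bernstein inequality, which bounds $\partial_tS$ almost linearly in $\sup\|S\|$. It implies that $S$ converges uniformly. An $L^p$ estimate of Deift--Zhou then yields that $e^{-ix^2/4t}q$ varies slowly on the scale $\sqrt t$. The sharp decay follows from an ODE along rays, in the manner of \cite{ls,it}.

To return to the map we need $t^\epsilon$ bounds for the linearized flow, whose coefficients are of size $C/t$ with $C$ large. We obtain them from a modified energy. The corresponding linear equation with constant coefficients was studied by Banica--Vega \cite{bv}.

\medskip
\emph{Organization.} Section 2 contains the estimates for the map and Section 3 those for $q$. Section 4 treats the scattering data. In Section 5 we prove the sharp decay of $q$ and bound the linearized flow. Theorem \ref{main} is proved in Section 6, and the other two results in Section 7.

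\medskip
\textbf{Notations.} We write $\|\cdot\|_p$ for the $L^p(\R)$ norm and $\|\cdot\|$ for the operator norm of a matrix. The Fourier transform is unitary. The number $\epsilon>0$ is arbitrarily small and may change from line to line. Estimates involving powers of $t$ are for $t\ge1$. We set
\[
L=x+2it\partial_x,\qquad V^\sharp(t,v)=t^{\frac12}e^{-itv^2}V(t,2tv),
\]
so that $\|V\|_2=\sqrt2\|V^\sharp\|_2$ and $(LV)^\sharp=i\partial_vV^\sharp$. Theorem \ref{main} is invariant under multiplying the metric by a constant. In Sections 2--6 we assume its hypotheses and normalize
\[
K(Q)=-4\nu,\qquad \nu\in\{0,1\}.
\]

\section{Conservation laws and decay of the map}

\subsection{The Cauchy problem and the parallel frame}

Choose $R_1<R$ such that (\ref{thr}) holds with $R_1$ in place of $R$. Replace $\mathcal N$ by a rotationally symmetric sphere which contains an isometric copy of a slightly larger disc. By \cite{rrs}, on a compact K\"ahler target, data in $W^{l,2}$ with $l\ge2$ give a unique global solution in $C(\R;W^{l,2})$. So we have a global smooth solution tending to $Q$ as $|x|\to\infty$, and $\|u_x\|_2$ is conserved. We show below that it stays in $\{r\le R_1\}$, so the change of target is harmless.

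Let $e$ be the unit section of $u^*T\mathcal N$ with $\nabla_xe=0$ and $e(t,-\infty)=\partial_{\re z}$, as in \cite{csu,rrs}. Identify $(a+bJ)e$ with $a+ib$. Let $q$ represent $u_x$, write $\nabla_te=AJe$, and put $\rho=|q|^2$ and $k=-\frac12K(u)$. The identities $\nabla_tu_x=\nabla_xu_t$ and $[\nabla_x,\nabla_t]=\mathbf R(u_x,u_t)$ give
\begin{align}\label{q}
iq_t+q_{xx}=Aq,\qquad A_x=k\rho_x,\qquad A(t,-\infty)=0 .
\end{align}
Thus
\begin{align}\label{B}
A=2\nu\rho+B,\qquad B=\int_{-\infty}^x(k-2\nu)\rho_x\,dx' .
\end{align}
On compact time intervals the real potential $A$ is bounded together with all its derivatives. Hence $q(t)$ is Schwartz, and so is $z(t)$ as long as $u$ stays in the disc. This justifies the integrations by parts below.

In polar coordinates (\ref{smf}) reads
\begin{align}\label{polar}
\mu_t+(g^2\theta_x)_x=0,\qquad \theta_t=\frac{r_{xx}}g-g'\theta_x^2 .
\end{align}
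These equations give $\mu_t\theta_x-\mu_x\theta_t=-\frac12\partial_x|u_x|^2$. Since $(\mu/g)'=1-\beta$, we obtain
\begin{align}\label{mom}
(\mu\theta_x)_t+\Pi_x=0,\qquad \Pi=\tfrac12|u_x|^2-\mu\theta_t=|u_x|^2+(\beta-\tfrac12)(g^2\theta_x^2-r_x^2)-\Big(\frac\mu gr_x\Big)_x .
\end{align}
The densities and fluxes in the two conservation laws are smooth functions of $z$ and its derivatives, also at $z=0$. So the laws hold everywhere. In particular the mass $\int\mu\,dx$ is conserved, and
\[
2\int_0^{\|r(t)\|_\infty}\sqrt\mu\,dr\le\int\sqrt\mu\,|r_x|\,dx\le\Big(\int\mu\,dx\Big)^{\frac12}\|u_x\|_2 .
\]
By continuity, $r\le R_1$ for all time. Consequently
\[
g\sim r,\quad \mu\sim r^2,\quad |k-2\nu|+|g'-1|+|\beta-\tfrac12|\lesssim r^2,\quad |k_x|\lesssim r|r_x|,\quad \|r\|_2+\|q\|_2\lesssim1 .
\]

The linearization of (\ref{smf}) is $\nabla_tV=J(\nabla_x^2V+\mathbf R(V,u_x)u_x)$. In the frame it is $\mathcal LV=0$, where
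\[
\mathcal LV=iV_t+V_{xx}-AV-2ikq\im(\bar qV).
\]
Let $\zeta$ represent the Killing field $\partial_\theta$ along $u$, and put $Y=x\zeta-2tq$. Rotations preserve (\ref{smf}), so $\mathcal L\zeta=0$. Also $\nabla_X\partial_\theta=g'JX$, so $\zeta_x=ig'q$. Using (\ref{q}) we find
\begin{align}\label{lin}
\mathcal Lq=\mathcal L\zeta=\mathcal L(Lq)=0,\qquad \mathcal LY=2i(g'-1)q .
\end{align}
Here $Lq$ represents the scaling field $xu_x+2tu_t$ used in \cite{li}. Note that
\begin{align}\label{Y}
|\zeta|=g,\qquad |Y|^2=g^2(x-2t\theta_x)^2+4t^2r_x^2,\qquad \|r\|_\infty^2\lesssim\|r_x\|_2\lesssim t^{-1}\|Y\|_2 .
\end{align}

\subsection{Morawetz and pseudoconformal estimates}

\begin{Lemma}\label{mor}
As $t\to\infty$, $\|r(t)\|_\infty\to0$.
\end{Lemma}
\begin{proof}
Let $m=\int_{-\infty}^x\mu\,dx'$. By (\ref{polar}) and (\ref{mom}),
\[
\frac d{dt}\int m\mu\theta_x\,dx=\int(\mu\Pi-\mu g^2\theta_x^2)\,dx=\int\mu\Big[(\tfrac52-\beta)r_x^2+(\beta-\tfrac12)g^2\theta_x^2\Big]dx .
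\]
The functional on the left is bounded, because $|\mu\theta_x|\lesssim r|q|$. The last integrand is nonnegative by (\ref{rep}). Choose $r_0>0$ with $\beta\le1$ on $(0,r_0]$, and let $\tilde r=\min(r,r_0)$. Then $\|\tilde r\|_\infty^6\lesssim\|r\|_2^2\|\tilde r\tilde r_x\|_2^2$ is integrable in time. Moreover $\mu$ is bounded in $H^1$ and Lipschitz in time with values in $H^{-1}$. So $\|r(t)\|_\infty$ is uniformly continuous, and the lemma follows.
\end{proof}

\begin{Proposition}\label{pc}
We have $\|Y\|_2\lesssim t^{\nu/2}$ and
\begin{align}\label{r}
\|r\|_\infty\lesssim t^{-\frac14},\qquad \|r_x\|_2+\|rq\|_2\lesssim t^{-\frac12}.
\end{align}
\end{Proposition}
\begin{proof}
Regard $G=g^2-2\mu$ as a smooth function of $\mu$. Then $G_\mu=2(g'-1)$, $G_{\mu\mu}=-2K$ and $\mu G_\mu-G=(2\beta-1)g^2$. Hence $G/\mu$ is nondecreasing and $G=4\nu\mu^2+O(\mu^3)$. In particular $G\ge0$, and $G\sim\mu^2$ if $\nu=1$. Define
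\[
\mathcal P=\int\big(x^2\mu-4tx\mu\theta_x+2t^2|u_x|^2\big)dx=\int\big(\mu(x-2t\theta_x)^2+2t^2r_x^2+2t^2G\theta_x^2\big)dx .
\]
By (\ref{polar}), (\ref{mom}) and conservation of energy,
\begin{align*}
\mathcal P'&=\int\big(2xG\theta_x-4t(\beta-\tfrac12)(g^2\theta_x^2-r_x^2)\big)dx\\
&=\int\big(2(x-2t\theta_x)G\theta_x+4t(\beta-\tfrac12)r_x^2+t(6G-2\mu G_\mu)\theta_x^2\big)dx .
\end{align*}
Since $G/\mu\lesssim r^2$, the first two terms contribute $O(\|r\|_\infty\mathcal P/t)$. In the third term the cubic Taylor coefficient cancels, so $6G-2\mu G_\mu=8\nu\mu^2+O(\mu^4)$. If $\nu=1$, this is at most $2G(1+Cr^2)$. If $\nu=0$, the third term contributes $O(t\|r\|_\infty^6)=O(\|r\|_\infty^2\mathcal P/t)$. In both cases
\[
t\mathcal P'\le(\nu+C\|r\|_\infty)\mathcal P .
\]
Lemma \ref{mor} gives $\mathcal P\lesssim t^{3/2}$. As $\|Y\|_2^2\lesssim\mathcal P$, (\ref{Y}) gives $\|r\|_\infty\lesssim t^{-1/8}$. A second application of Gronwall's inequality gives $\mathcal P\lesssim t^\nu$. The claims now follow from (\ref{Y}) and, when $\nu=1$, from $G\sim r^4$.
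\end{proof}

\section{Estimates of $Lq$ and $L^2q$}

Let $f=e^{-ix^2/4t}q$, so that $|L^lq|=(2t)^l|\partial_x^lf|$. It solves
\begin{align}\label{f}
f_t=i(f_{xx}-2\nu|f|^2f)-t^{-1}(xf_x+\tfrac12f)-iBf .
\end{align}

\subsection{First order estimates}

Put $H_1=\int(|f_x|^2+\nu|f|^4)\,dx$.

\begin{Lemma}\label{H1o}
We have $\|xq\|_2\lesssim t$, and $H_1(t)\to0$ as $t\to\infty$.
\end{Lemma}
\begin{proof}
Let $j=\im(\bar qq_x)$. Then $\rho_t=-2j_x$ and $j_t=\partial_x(\frac12\rho_{xx}-2|q_x|^2)-\rho A_x$. With $n=\int_{-\infty}^x\rho\,dx'$ we get
\[
\frac d{dt}\int nj\,dx=\int(\rho_x^2+\nu\rho^3-n\rho B_x)\,dx\ge\tfrac12\|\rho_x\|_2^2-C\|r^2q\|_2^2\|\rho\|_\infty .
\]
Let $X=1+\sup_{[1,T]}\|q_x\|_2$. Since $\|r^2q\|_2^2\lesssim t^{-3/2}$ and $\|\rho\|_\infty\lesssim X$, it follows that $\int_1^T\|\rho_x\|_2^2dt\lesssim X$.

Next let $E=\int(|q_x|^2+\frac12k\rho^2)dx$. Then $E'=\int(2k_xj\rho+\frac12k_t\rho^2)dx$. We use
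\[
\|k_x\|_2\lesssim t^{-\frac34},\qquad \|q\|_\infty^3\lesssim\|q\|_2\|\rho_x\|_2 .
\]
Since $k$ is a smooth function of $\mu$, (\ref{polar}) gives
\[
\Big|\int k_t\rho^2dx\Big|=\Big|\int g^2\theta_x(k_\mu\rho^2)_x\,dx\Big|\lesssim\int(r|q|^3|\rho_x|+r^2|q|^6)\,dx\lesssim\|\rho_x\|_2^2 .
\]
So $|E'|\lesssim t^{-3/4}\|\rho_x\|_2X+\|\rho_x\|_2^2$ on $[1,T]$, and integration gives $X^2\lesssim X^{3/2}$. Thus $\|q_x\|_2$ is bounded, $\rho_x\in L^2_{t,x}$ and $E'\in L^1_t$. From $\frac d{dt}\int x^2\rho\,dx=4\int xj\,dx$ we get $\|xq\|_2\lesssim t$.

Finally let $P=\|Lq\|_2^2+2t^2\int k\rho^2dx=\int(x^2\rho-4txj)dx+4t^2E$. Then
\[
P'=2t\int k\rho^2dx+4t^2E'-2t\int xk_x\rho^2dx\le\frac Pt+Ct^2\big(|E'|+t^{-\frac34}\|\rho_x\|_2\big).
\]
The last bracket is integrable, so integrating $(P/t)'$ gives $\limsup P/t^2\le0$. Since $0\le H_1=P/4t^2+O(\|r\|_\infty^2)$, we are done.
\end{proof}

\begin{Proposition}\label{H1}
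We have $H_1\lesssim t^{\nu-2}$.
\end{Proposition}
\begin{proof}
By (\ref{f}) and $|B_x|\lesssim r^2|f||f_x|$,
\begin{align}\label{dH1}
H_1'=-\frac1t\int(2|f_x|^2+\nu|f|^4)dx-2\int B_x\im(\bar ff_x)dx\le\Big(\frac{\nu-2}t+C\|rq\|_\infty^2\Big)H_1 .
\end{align}
Let $\eta=H_1^{1/2}+t^{-1/2}$, $v=x/2t$ and $y=Y/2t=v\zeta-q$. We have $Y_x=\zeta+iLq+ix(g'-1)q$, so $\|y_x\|_2\lesssim\eta$. Together with $\|y\|_2\lesssim t^{-1/2}$ this gives $\|ry\|_\infty^2\lesssim t^{-1}\eta$. Also $\|vr^2\|_2\lesssim\|rq\|_2+\|y\|_2\lesssim t^{-1/2}$, and therefore
\[
\|vr^3\|_\infty\le\|\partial_x(vr^3)\|_1\lesssim\|vr^2\|_2\|r_x\|_2+t^{-1}\|r\|_3^3\lesssim t^{-1}.
\]
From $|q|\lesssim|v|r+|y|$ we get $r^2|q|^2\lesssim t^{-1}|q|+r|q|\cdot r|y|$. Hence
\[
\|rq\|_\infty^2\lesssim t^{-1}(\|q\|_\infty+\eta)\lesssim t^{-1}\eta^{\frac12}.
\]
Since $\eta\to0$, (\ref{dH1}) first gives $H_1\lesssim t^{-1/2}$. Then $\|rq\|_\infty^2$ is integrable, and (\ref{dH1}) gives the claim.
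\end{proof}

If $\nu=0$, we have proved $\|Lq\|_2+\|Y\|_2\lesssim1$, and hence $\|q\|_\infty\lesssim t^{-1/2}$. This is all that Section 6 needs. \emph{From here to the end of Section 5 we assume $\nu=1$.}

\subsection{Second order estimates}

\begin{Proposition}\label{H2}
We have
\begin{gather}
\|f_{xx}\|_2+\|ff_x\|_2+\|f^3\|_2+t^{-\frac12}\|f_x\|_2\lesssim t^{-1},\label{f2}\\
\|f\|_\infty\lesssim t^{-\frac25},\qquad\|f_x\|_\infty\lesssim t^{-\frac45},\qquad \|B_x\|_1\lesssim t^{-\frac43},\qquad\|B_x\|_\infty\lesssim t^{-\frac{17}{10}}.\label{finf}
\end{gather}
\end{Proposition}
\begin{proof}
The functional
\[
H_2=\int\big(|f_{xx}|^2+6|f|^2|f_x|^2+(\partial_x|f|^2)^2+2|f|^6\big)dx
\]
is conserved by $f_t=i(f_{xx}-2|f|^2f)$; see \cite{zs}. Under $f\mapsto\Lambda^{1/2}f(\Lambda\cdot)$ its four nonnegative terms scale like $\Lambda^4,\Lambda^3,\Lambda^3,\Lambda^2$. So (\ref{f}) gives
\[
H_2'\le-\frac2tH_2+C\|f_{xx}\|_2\big(\|B_xf_x\|_2+\|B_{xx}f\|_2\big)+C\int|B_x||f|^3|f_x|\,dx .
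\]
Here $|B_{xx}|\lesssim r|r_x||f||f_x|+r^2(|f_x|^2+|f||f_{xx}|)$. The error terms are therefore bounded by a multiple of
\[
\|rf\|_\infty^2H_2+H_2^{\frac12}\|f_x\|_\infty\big(\|r^2f\|_\infty\|f_x\|_2+\|rf^2\|_\infty\|r_x\|_2\big).
\]
By Proposition \ref{H1}, $\|f\|_\infty^3\lesssim\|f^2\|_2\|f_x\|_2\lesssim t^{-1}$ and $\|f_x\|_\infty\lesssim t^{-1/4}H_2^{1/4}$. With (\ref{r}) we obtain
\[
(t^2H_2)'\le Ct^{-\frac76}(t^2H_2)+Ct^{-\frac{13}{12}}(t^2H_2)^{\frac34}.
\]
So $H_2\lesssim t^{-2}$, which proves (\ref{f2}). The bounds (\ref{finf}) follow from $\|r\|_6\lesssim t^{-1/6}$ and
\begin{gather*}
\|f\|_\infty^5\lesssim\|f^3\|_2\|ff_x\|_2,\qquad\|f_x\|_3^3\lesssim\|ff_x\|_2\|f_{xx}\|_2,\qquad\|f_x\|_\infty^{5/2}\lesssim\|f_x\|_3^{3/2}\|f_{xx}\|_2,\\
\|B_x\|_1\lesssim\|r\|_6\|rq\|_2\|f_x\|_3,\qquad\|B_x\|_\infty\lesssim\|r\|_\infty^2\|f\|_\infty\|f_x\|_\infty .\qedhere
\end{gather*}
\end{proof}

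\section{Global bounds of the scattering data}

The aim of this section is the following estimate for $w=q^\sharp$. Put $\delta=\frac1{200}$.

\begin{Proposition}\label{slow}
If $|h|\le t^{-\frac12+\delta}$, then $\|w(t,\cdot+h)-w(t)\|_\infty\lesssim t^{-\delta}$.
\end{Proposition}

All estimates below are immediate on bounded time intervals, so we take $t$ large.

\subsection{The Zakharov--Shabat system}

Let $\sigma=\frac12\operatorname{diag}(1,-1)$ and $\Theta=\lambda x-\lambda^2t$. For a scalar $a$ write $\mathbf a=\left(\begin{smallmatrix}0&a\\ \bar a&0\end{smallmatrix}\right)$. We recall the standard scattering theory for a Schwartz potential; see \cite{dz}. For $\lambda\in\R$, let $\Psi_\pm\in SU(1,1)$ solve
\begin{align}\label{zs}
\Psi_x=\mathcal U\Psi,\qquad\mathcal U=i\lambda\sigma+\mathbf q,\qquad\Psi_\pm e^{-i\Theta\sigma}\to I\quad\text{as }x\to\pm\infty .
\end{align}
Put $S(t,\lambda)=\Psi_+^{-1}\Psi_-$ and $\mathsf r=S_{12}/S_{11}$. Then $\mathsf r(t)$ is Schwartz and $1-|\mathsf r|^2=|S_{11}|^{-2}$. The trace formula $\int\ln|S_{11}|^2d\lambda=2\pi\|q\|_2^2$ gives $\|\mathsf r(t)\|_2\lesssim1$. The matrices
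\begin{align}\label{M}
M^+=\Psi_-\begin{pmatrix}1&0\\-\bar{\mathsf r}&1\end{pmatrix}e^{-i\Theta\sigma},\qquad M^-=\Psi_-\begin{pmatrix}1&-\mathsf r\\0&1\end{pmatrix}e^{-i\Theta\sigma}
\end{align}
are the boundary values of a function $M$ analytic in $\lambda\in\C\setminus\R$, with $\det M=1$ and $M=I+O(|\lambda|^{-1})$. They satisfy
\[
M^+=M^-\mathsf v,\qquad\mathsf v=\begin{pmatrix}1-|\mathsf r|^2&\mathsf re^{i\Theta}\\-\bar{\mathsf r}e^{-i\Theta}&1\end{pmatrix}.
\]
For $\im\lambda>0$, the second column of $M$ is proportional to the solution of $\Psi_x=\mathcal U\Psi$ that decays at $-\infty$. Let $C^-$ be the lower boundary value of the Cauchy integral, and $C_{\mathsf v}F=C^-(F(\mathsf v-I))$. Then $(1-C_{\mathsf v})(M^--I)=C^-(\mathsf v-I)$. We use the following result of Deift--Zhou.

\begin{Theorem}[{\cite[Proposition 4.30]{dz}}]\label{DZ}
Let $\mathsf v$ be formed as above from a fixed continuous function $\mathsf r$ which vanishes at infinity and has $\|\mathsf r\|_\infty<1$. For $2\le p<\infty$ there is $t_0$ such that $(1-C_{\mathsf v})^{-1}$ exists and is bounded on $L^p(\R)$, uniformly for $t\ge t_0$ and $x\in\R$.
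\end{Theorem}

Let
\[
\mathcal V=-\lambda\mathcal U+2i\sigma(\mathbf q_x-|q|^2I)-iB\sigma .
\]
By (\ref{q}) and (\ref{B}), $\mathcal U_t-\mathcal V_x+[\mathcal U,\mathcal V]=iB_x\sigma$. So $\Psi_+^{-1}(\partial_t-\mathcal V)\Psi_-$ has $x$-derivative $iB_x\Psi_+^{-1}\sigma\Psi_-$. It tends to $0$ at $-\infty$ and to $S_t+iB(t,+\infty)\sigma S$ at $+\infty$. Hence
\begin{align}\label{St}
S_t=i\int B_x(\Xi-\sigma S)\,dx,\qquad\Xi=\Psi_+^{-1}\sigma\Psi_- .
\end{align}

We also use $\Phi_\pm=e^{-ix^2\sigma/4t}\Psi_\pm$. With $\xi=\frac x{2t}-\lambda$,
\begin{align}\label{Phi}
\partial_x\Phi_\pm=(-i\xi\sigma+\mathbf f)\Phi_\pm,\qquad\Phi_\pm e^{it\xi^2\sigma}\to I\quad\text{as }x\to\pm\infty .
\end{align}
Set $D=t^{2/3}$. The next lemma shows that solutions can grow only within distance $D$ of $x=2t\lambda$.

\begin{Lemma}\label{out}
If $\lambda\in\R$ and $\pm(x-2t\lambda)\ge D$, then $\|\Psi_\pm(x,\lambda)\|=\|\Psi_\pm(x,\lambda)^{-1}\|\lesssim1$.
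\end{Lemma}
\begin{proof}
On these half-lines $|\xi|\ge\frac12t^{-1/3}$. Let $n=-if/\xi+f_x/\xi^2$. By (\ref{finf}), $|n|\le\frac12$ for large $t$. Writing $\Phi_\pm=(I+\mathbf n)N$, we find
\[
N_x=\big[-i\xi\sigma+(I+\mathbf n)^{-1}(\mathbf d+\mathbf f\mathbf n)\big]N,\qquad d=f-i\xi n-n_x=\frac f{2it\xi^2}-\frac{f_{xx}}{\xi^2}+\frac{f_x}{t\xi^3}.
\]
Since $\mathbf f\mathbf n=2i|f|^2\xi^{-1}\sigma+O(|ff_x|\xi^{-2})$, the coefficient is skew-Hermitian up to an error
\[
O\Big(\xi^{-2}\big(|f_{xx}|+|ff_x|+|f|^3+t^{-1}|f|+t^{-\frac23}|f_x|\big)\Big).
\]
The $L^2_x$ norm of $\xi^{-2}$ on the half-line is $O(t)$. So by (\ref{f2}) the error is bounded in $L^1_x$, and Gronwall's inequality applies.
\end{proof}

\subsection{Convergence of the scattering matrix}

Fix $\lambda_0\in\R$, and set
\[
x_\pm=2t\lambda_0\pm2D,\qquad\mathcal I=[x_-,x_+],\qquad\Omega=\{\lambda\in\R:|\lambda-\lambda_0|\le D/2t\}.
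\]
Write $B_x=\|B_x\|_\infty b$, with $b$ real and $|b|\le1$. For $\lambda,\omega\in\C$ and $x\in\mathcal I$, define $T(x;\lambda,\omega)$ by
\[
T_x=\big(i(\lambda+\omega b)\sigma+\mathbf q\big)T,\qquad T(x_-)=I .
\]
It is entire in $(\lambda,\omega)$ and has determinant one. By Lemma \ref{out},
\begin{align}\label{TS}
\|T(x;\lambda,0)\|\sim\|\Psi_-(x,\lambda)\|,\qquad\|T(x_+;\lambda,0)\|\sim\|S(\lambda)\|\qquad\text{for }\lambda\in\Omega .
\end{align}
For fixed $x$, the function $\ell(\lambda,\omega)=\ln\|T(x;\lambda,\omega)\|$ is subharmonic in $\lambda$. Since $\|q\|_{L^1(\mathcal I)}\lesssim D^{1/2}$,
\[
0\le\ell(\lambda,\omega)\le CD^{\frac12}+2D(|\im\lambda|+|\omega|).
\]
Let $P_y$ be the Poisson kernel at height $y$, and let $*$ denote convolution along horizontal lines. The Phragm\'en--Lindel\"of principle in a half-plane gives
\begin{align}\label{PL}
\ell(\lambda\pm i/D,\omega)\le2+\big(P_{1/D}*\ell(\cdot,\omega)\big)(\lambda),\qquad\lambda\in\C .
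\end{align}
For $0<y\le2/D$ we also have
\begin{align}\label{tail}
\int_{\R\setminus\Omega}P_y(\lambda_0-\lambda)\,\ell(\lambda,0)\,d\lambda\lesssim tD^{-2}\cdot D^{\frac12}=1 .
\end{align}

The following is the Bernstein type inequality mentioned in the introduction. Let $\mathcal A(t)=e\sup_{\lambda\in\R}\|S(t,\lambda)\|$. It is locally bounded, since $\|S\|\le e^{\|q\|_1}$.

\begin{Lemma}\label{bern}
We have $\|\partial_\omega T(x_+;\lambda_0,0)\|\lesssim D\mathcal A\ln\mathcal A$.
\end{Lemma}
\begin{proof}
Take $x=x_+$. Suppose $\im\lambda>|\omega|$. A column solution $(\phi_1,\phi_2)$ of the equation for $T$ satisfies
\begin{align}\label{mono}
\partial_x(|\phi_2|^2-|\phi_1|^2)=\im(\lambda+\omega b)(|\phi_1|^2+|\phi_2|^2)\ge0 .
\end{align}
Thus $|T_{21}s+T_{22}|^2-|T_{11}s+T_{12}|^2\ge1-|s|^2$ for $|s|<1$. It follows that $|T_{22}|\ge\max(1,|T_{12}|,|T_{21}|)$ and $|T_{11}|\le3|T_{22}|$. So, for $\im\lambda=1/D$, the function $\ln|T_{22}|=\ell+O(1)$ is nonnegative and harmonic in $|\omega|<1/D$.

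Let $\varkappa=1/(2\ln\mathcal A)\le\frac12$ and $|\omega|=\varkappa/D$. Harnack's inequality gives
\[
\ell(\lambda+i/D,\omega)\le C+(1+4\varkappa)\,\ell(\lambda+i/D,0),\qquad\lambda\in\R .
\]
Apply (\ref{PL}) with the minus sign, then this inequality, then (\ref{PL}) with the plus sign. By (\ref{TS}) and (\ref{tail}) we get
\[
\ell(\lambda_0,\omega)\le C+(1+4\varkappa)\big(P_{2/D}*\ell(\cdot,0)\big)(\lambda_0)\le C+(1+4\varkappa)\ln\mathcal A\le C+\ln\mathcal A .
\]
Cauchy's estimate on the circle $|\omega|=\varkappa/D$ finishes the proof.
\end{proof}

\begin{Lemma}\label{conv}
The matrix $S(t,\lambda)$ is bounded and converges uniformly in $\lambda\in\R$ as $t\to\infty$. Moreover
\begin{align}\label{jost}
\sup_{x,\lambda\in\R}\big(\|\Psi_\pm\|+\|M^\pm\|\big)\lesssim t^\epsilon .
\end{align}
\end{Lemma}
\begin{proof}
At $\lambda=\lambda_0$, Duhamel's formula gives
\[
i\int_{\mathcal I}B_x\Xi\,dx=\|B_x\|_\infty\,\Psi_+(x_+)^{-1}\,\partial_\omega T(x_+;\lambda_0,0)\,\Psi_-(x_-).
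\]
Outside $\mathcal I$ we have $\|\Xi\|\lesssim\mathcal A$, by Lemma \ref{out} and $\Psi_-=\Psi_+S$. So (\ref{St}), (\ref{finf}) and Lemma \ref{bern} yield
\[
\sup_\lambda\|S_t\|\lesssim\big(\|B_x\|_1+D\|B_x\|_\infty\big)\mathcal A\ln\mathcal A\lesssim t^{-\frac{31}{30}}\mathcal A\ln\mathcal A .
\]
Hence $\ln\ln\mathcal A$ is bounded, and $S$ converges uniformly.

In particular $\mathsf r(t)$ converges uniformly to a function $\mathsf r_\infty$ which satisfies the hypotheses of Theorem \ref{DZ}. Replacing $\mathsf r_\infty$ by $\mathsf r(t)$ changes $C_{\mathsf v}$ by $O(\|\mathsf r(t)-\mathsf r_\infty\|_\infty)$ in operator norm. A Neumann series therefore gives
\[
\sup_x\|M^--I\|_{L^p_\lambda}\lesssim_p\|\mathsf r(t)\|_p\lesssim1
\]
for each $p\in[2,\infty)$ and large $t$. Let $x\in\mathcal I$. Use (\ref{PL}) twice with $\omega=0$, then (\ref{tail}), (\ref{TS}), (\ref{M}) and Jensen's inequality:
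\[
\ell(\lambda_0,0)\le C+\frac1p\ln\int P_{2/D}(\lambda_0-\lambda)\big(1+\|M^-(x,\lambda)-I\|\big)^pd\lambda\le C_p+\frac1p\ln D .
\]
Thus $\|\Psi_-(x,\lambda_0)\|\lesssim_pD^{1/p}$ on $\mathcal I$. Outside $\mathcal I$ it is bounded by Lemma \ref{out}. Since $S$ is bounded, (\ref{jost}) follows.
\end{proof}

\subsection{H\"older bounds and slow variation}

\begin{Lemma}\label{hol}
For each $\alpha\in(0,\frac49)$, $\|\mathsf r(t,\cdot+h)-\mathsf r(t)\|_\infty\lesssim|h|^\alpha$ uniformly in $t\ge1$.
\end{Lemma}
\begin{proof}
The field $\partial_\lambda+2t\partial_x$ annihilates $\xi$. So (\ref{Phi}) gives
\[
(\partial_\lambda+2t\partial_x)\Phi_\pm=\Phi_\pm\Gamma_\pm,\qquad\Gamma_\pm=2t\int_{\pm\infty}^x\Phi_\pm^{-1}\mathbf f_x\Phi_\pm\,dx' .
\]
Let $N=\Phi_\pm^{-1}\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\Phi_\pm$. By (\ref{jost}), $N=O(t^\epsilon)$ and $N_x=i\xi N+O(t^\epsilon|f|)$. With $\chi=(i\xi+t^{-1/2})^{-1}$ we have
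\[
N=\chi N_x+O\big(t^\epsilon|\chi|(t^{-\frac12}+|f|)\big),\qquad\|\chi\|_\infty\le t^{\frac12},\quad\|\chi\|_{L^2_x}\lesssim t^{\frac34},\quad|\chi_x|\le t^{-\frac12}|\chi| .
\]
Integrating by parts on any interval,
\[
\Big\|\int f_xN\,dx\Big\|\lesssim t^\epsilon\Big(t^{\frac12}\|f_x\|_\infty+t^{\frac34}\big(\|f_{xx}\|_2+t^{-\frac12}\|f_x\|_2+\|ff_x\|_2\big)\Big)\lesssim t^{-\frac14+\epsilon}.
\]
The term with $\bar f_x$ is the same with $\xi$ replaced by $-\xi$. Hence $\|\Gamma_\pm\|\lesssim t^{3/4+\epsilon}$. Now
\[
\partial_\lambda S=S\Gamma_--\Gamma_+S,\qquad\partial_\lambda\Xi=\Xi\Gamma_--\Gamma_+\Xi-2t\Psi_+^{-1}[\sigma,\mathbf q]\Psi_-,
\]
and both are $O(t^{3/4+\epsilon})$. By (\ref{St}), $\|S_t\|\lesssim t^{-\frac43+\epsilon}$ and $\|\partial_\lambda S_t\|\lesssim t^{-\frac43+\frac34+\epsilon}$. So the $C^\alpha$ seminorm of $S_t$ is $O(t^{-\frac43+\frac34\alpha+\epsilon})$, which is integrable for $\alpha<\frac49$. Since $|S_{11}|\ge1$, the bound passes from $S$ to $\mathsf r$.
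\end{proof}

\begin{proof}[Proof of Proposition \ref{slow}]
Fix $t$ and $x$. Let $q_h$ be the potential obtained by replacing $f$ with $f(\cdot+2th)$. By (\ref{Phi}), its functions $\Phi_\pm$ are $\Phi_\pm(x+2th,\lambda+h)$. So its reflection coefficient is $\mathsf r(\cdot+h)$, and its matrix $M_h$ also satisfies (\ref{jost}).

Put $\kappa=t^{-0.295}$ and $\lambda_*=\frac x{2t}+i\kappa$. The function $M_hM^{-1}-I$ is $O(|\lambda|^{-1})$ at infinity and has additive jump $M_h^-(\mathsf v_h-\mathsf v)(M^+)^{-1}$ across $\R$. Use the Plemelj formula, and interpolate Lemma \ref{hol} with the $L^2$ bound for $\mathsf r$. Taking $p$ large and $\alpha$ close to $\frac49$, we obtain
\begin{align}\label{MM}
\|(M_hM^{-1})(x,\lambda_*)-I\|\lesssim t^\epsilon\kappa^{-\frac1p}\|\mathsf r(\cdot+h)-\mathsf r\|_p\lesssim t^{\epsilon}\kappa^{-\frac1p}|h|^{0.44}\lesssim t^{-0.21}.
\end{align}

Let $n(y)=e^{-iy^2/4t}(M_{12}/M_{22})(y,\lambda_*)$, and define $n_h$ likewise. By (\ref{mono}) with $\omega=0$, $|n|,|n_h|\le1$. So (\ref{MM}) gives $|n_h(x)-n(x)|\lesssim t^{-0.21}$. The function $n$ solves the Riccati equation
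\[
n_y=-\Big(\kappa+\frac{i(y-x)}{2t}\Big)n+f-\bar fn^2 .
\]
Thus $\|n\|_\infty\le2\|f\|_\infty/\kappa$, and $n(x)=\int_0^\infty e^{-\kappa s+is^2/4t}(f-\bar fn^2)(x-s)\,ds$. By (\ref{finf}),
\[
|\kappa n(x)-f(x)|\lesssim\frac{\|f_x\|_\infty}\kappa+\frac{\|f\|_\infty}{t\kappa^2}+\frac{\|f\|_\infty^3}{\kappa^2}\lesssim t^{-0.505}.
\]
The same bound holds for $\kappa n_h(x)-f(x+2th)$. Therefore $|f(x+2th)-f(x)|\lesssim t^{-0.505}=t^{-1/2-\delta}$. Since $w(t,v)=t^{1/2}f(t,2tv)$, this is the claim.
\end{proof}

\section{Sharp decay of $q$ and estimates of the linearized flow}

The function $w$ solves
\begin{align}\label{w}
iw_t+\frac1{4t^2}w_{vv}=\frac2t|w|^2w+Bw,\qquad\|B\|_\infty\lesssim t^{-\frac43}.
\end{align}
Fix a nonnegative $\varphi\in C_c^\infty(-1,1)$ with integral one, and put $\varphi_h=h^{-1}\varphi(\cdot/h)$. Define $a=\sqrt2\,\varphi_h*w$ with $h=t^{-1/2+\delta}$.

\begin{Lemma}\label{a}
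We have $\|q\|_\infty\lesssim t^{-1/2}$ and, uniformly in $v$,
\begin{align}\label{aa}
|a|\lesssim1,\qquad|a-\sqrt2w|+t^{-\frac12}|a_v|+t^{-1}|a_{vv}|+\big|ta_t+i|a|^2a\big|\lesssim t^{-\delta}.
\end{align}
\end{Lemma}
\begin{proof}
The kernels $h\varphi_h'$, $h^2\varphi_h''$ and $t\partial_t\varphi_h$ have integral zero and bounded $L^1$ norm. So Proposition \ref{slow} gives the bounds for $a-\sqrt2w$, $a_v$ and $a_{vv}$, and also $|t(\partial_t\varphi_h)*w|\lesssim t^{-\delta}$. On $[v-h,v+h]$ the oscillation of $w$ is $O(t^{-\delta})$, and that of $|w|^2$ is $O(t^{-\delta}(1+|a(v)|))$. A covariance is bounded by the product of the oscillations, so
\[
\varphi_h*(|w|^2w)=(\varphi_h*|w|^2)(\varphi_h*w)+O\big(t^{-2\delta}(1+|a|)\big).
\]
Hence (\ref{w}) gives $ita_t=2(\varphi_h*|w|^2)a+O(t^{-\delta}(1+|a|))$. The coefficient of $a$ is real, so $a$ is bounded by Gronwall's inequality. The remaining assertions follow.
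\end{proof}

\begin{Proposition}\label{flow}
Let $V\in C^1([1,\infty);\mathcal S)$. For every $\epsilon>0$,
\[
t^{-\epsilon}\|V(t)\|_2\lesssim_\epsilon\|V(1)\|_2+\int_1^t\tau^{-\epsilon}\|\mathcal LV(\tau)\|_2\,d\tau .
\]
\end{Proposition}
\begin{proof}
Let $U=V^\sharp$, $s=-\frac1{4t}\partial_v^2$, and $\bar aU=b_1+ib_2$ with $b_1,b_2$ real. A dot denotes $t\partial_t$, and $\langle\cdot,\cdot\rangle$ is the real $L^2$ inner product. Put $\mathcal E=t^{-\delta}\|U\|_2+t\|\mathcal LV\|_2$. By (\ref{aa}) and $|k-2|+t|B|\lesssim t^{-1/3}$,
\[
\dot U=-i(s+|a|^2)U+2ab_2+O_{L^2}(\mathcal E),\qquad\dot b_2=-\re(\bar a\,sU)+O_{L^2}(\mathcal E).
\]
Let $a_0=\sup|a|$, $\Lambda=2a_0^2+1$ and $\mathcal R=(s+\Lambda)^{-1}$. For $0<\gamma\le1$ define
\[
F=\langle(s+\gamma)\mathcal RU,U\rangle+2\langle\mathcal Rb_2,b_2\rangle\sim_\gamma\|U\|_2^2 .
\]
Note that $(s+\gamma)\mathcal R=1-(\Lambda-\gamma)\mathcal R$, and that $\dot{\mathcal R}=s\mathcal R^2=\mathcal T^*\mathcal T$ with $\mathcal T=(4t)^{-1/2}\partial_v\mathcal R$.

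The operators $\mathcal R$, $\mathcal R^{1/2}$ and $\mathcal T$ have real integrable kernels whose first absolute moments are $O(t^{-1/2})$. By (\ref{aa}), their commutators with $a$, $\bar a$ and $|a|^2$ have norm $O(t^{-\delta})$ on $L^2$. The same is true of $[s,a]\mathcal R$. Therefore, up to errors $O(\mathcal E\|U\|_2)$,
\begin{align*}
\dot F&=-(\Lambda-\gamma)\|\mathcal TU\|_2^2+2\|\mathcal Tb_2\|_2^2+4\langle(s+\gamma)\mathcal Rb_1,b_2\rangle-4\langle s\mathcal Rb_1,b_2\rangle\\
&\le-(\Lambda-\gamma-2a_0^2)\|\mathcal TU\|_2^2+4\gamma a_0\|\mathcal R^{\frac12}U\|_2\|\mathcal R^{\frac12}b_2\|_2\le4a_0\sqrt\gamma\,F .
\end{align*}
Thus $\dot F\le(4a_0\sqrt\gamma+C_\gamma t^{-\delta})F+C_\gamma t\|\mathcal LV\|_2\sqrt F$. Choose $\gamma$ with $2a_0\sqrt\gamma\le\epsilon$ and apply Gronwall's inequality.
\end{proof}

\begin{Corollary}\label{eps}
For every $\epsilon>0$, $\|Lq\|_2+\|Y\|_2\lesssim t^\epsilon$.
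\end{Corollary}
\begin{proof}
The bound for $Lq$ follows from (\ref{lin}). By (\ref{lin}), (\ref{Y}) and (\ref{r}),
\[
\|\mathcal LY\|_2\lesssim\|r\|_\infty\|rq\|_2\lesssim t^{-1}\|Y\|_2^{1/2}.
\]
So $X=\sup_{[1,T]}t^{-\epsilon}\|Y\|_2$ satisfies $X\lesssim_\epsilon1+X^{1/2}$, uniformly in $T$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\nu\in\{0,1\}$ again. In both cases we have shown
\[
\|q\|_\infty\lesssim t^{-\frac12},\qquad\|Lq\|_2+\|Y\|_2\lesssim t^\epsilon .
\]
By (\ref{Y}) and (\ref{B}), $\|r\|_\infty^2\lesssim t^{-1+\epsilon}$ and $\|B\|_\infty\lesssim t^{-2+\epsilon}$. Since $L\zeta=Y-2t(g'-1)q$, we also have $\|L\zeta\|_2\lesssim t^\epsilon$.

\textbf{Step 1. Asymptotics in the frame.} Let $Z=\zeta^\sharp$. The last term of $\mathcal L\zeta$ is $O_{L^2}(t^{-2+\epsilon})$, because $2t\im(\bar q\zeta)=-\im(\bar Y\zeta)$. So both $W=w$ and $W=Z$ satisfy
\[
iW_t+\frac1{4t^2}W_{vv}=\frac{2\nu}t|w|^2W+O_{L^2}(t^{-2+\epsilon}),\qquad\|W\|_{H^1}\lesssim t^\epsilon .
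\]
Let $\mathcal O$ denote any function of $v$ whose $L^2$ norm is $O(t^{-1/2+\epsilon})$ and whose $L^\infty$ norm is $O(t^{-1/4+\epsilon})$. Put $\underline W=\varphi_{t^{-1/2}}*W$. The $H^1$ bounds give
\[
W=\underline W+\mathcal O,\qquad it\,\underline W_t=2\nu|\underline w|^2\underline W+\mathcal O .
\]
Thus $t\partial_t|\underline W|=\mathcal O$. So $\underline W$ is bounded, and $|\underline w|=m_\infty+\mathcal O$ for some bounded continuous $m_\infty$. Then $t\partial_t(\underline We^{2i\nu m_\infty^2\ln t})=\mathcal O$, and integration gives
\begin{align}\label{W}
W=W_\infty e^{-2i\nu|w_\infty|^2\ln t}+\mathcal O .
\end{align}
Here $w_\infty,Z_\infty\in L^2\cap L^\infty$ are continuous and $|w_\infty|=m_\infty$. From $w=vZ-Y^\sharp/2t$ we get $w_\infty=vZ_\infty$. Since $|z|\sim|\zeta|$ and $|z_x|\sim|q|$, (\ref{decay}) follows.

\textbf{Step 2. Return to the map.} The unit field $e_*=e^{-\theta J}\partial_r$ is smooth across $Q$, and $\nabla_xe_*=(g'-1)\theta_xJe_*$. Hence $e_*=e^{\vartheta J}e$, where $\vartheta=\int_{-\infty}^x(g'-1)\theta_x\,dx'$. It follows that $\zeta=ige^{i(\theta+\vartheta)}$ and $q=(r_x+ig\theta_x)e^{i(\theta+\vartheta)}$. So
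\begin{align}\label{back}
z=-i\zeta e^{-i\vartheta}+O(r^3),\qquad z_x=qe^{-i\vartheta}+O(r^2|q|).
\end{align}
We have $g'-1=2\nu g^2+O(r^4)$ and $g^2\theta_x=\re(\bar\zeta q)$. By (\ref{W}), uniformly in $v$,
\[
\vartheta(t,2tv)=\vartheta_\infty(v)+O(t^{-\frac12+\epsilon}),\qquad\vartheta_\infty(v)=4\nu\int_{-\infty}^vv'|Z_\infty(v')|^2dv' .
\]
Set $\psi=-i(2i)^{1/2}Z_\infty e^{-i\vartheta_\infty}$. Then $-2\nu|w_\infty|^2=\frac14K(Q)|v\psi|^2$, and (\ref{W}) and (\ref{back}) give (\ref{asy}) with the stated remainders.

If $K(Q)=0$, the logarithmic phase is absent. For every $\phi\in L^2$, the difference $e^{it\Delta}\phi-(2it)^{-1/2}e^{ix^2/4t}\widehat\phi(x/2t)$ tends to zero in $L^2$. Applying this to $z_\infty$ and $\partial_xz_\infty$ gives scattering in $H^1$. \qed

\section{Proofs of Corollary \ref{cor} and Theorem \ref{sol}}

\begin{proof}[Proof of Corollary \ref{cor}]
We verify (\ref{rep}) with $R=\infty$. Since $(2\mu g'-g^2)'=-2K\mu g\ge0$, we have $\beta\ge\frac12$.

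In case (a), put $b=\frac52a$. Sturm comparison gives $a\coth(ar)\le g'/g\le b\coth(br)$. The lower bound implies $\mu/g\le a^{-1}\tanh(ar/2)$. Hence $\beta\le\frac ba\tanh(ar/2)\coth(br)\le\frac52$.

In case (b), $g'g^{-8/5}$ is nonincreasing. So
\[
\tfrac52g(r)^{\frac25}=\int_0^rg'g^{-\frac85}\cdot g\,ds\ge g'(r)g(r)^{-\frac85}\mu(r),
\]
which is $\beta\le\frac52$. If $|K|$ is nonincreasing, comparison on $[0,r]$ with the constant curvature $K(r)$ gives $(g'/g)^2\ge|K(r)|$, so (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sol}]
We use the usual precessing traveling wave ansatz $r=\phi(x-t)$, $\theta=\omega t+\chi(x-t)$. The system (\ref{polar}) holds if
\[
\chi'=\frac\mu{g^2}(\phi),\qquad\phi''=\tfrac12\mathcal W'(\phi),\qquad\text{where }\mathcal W=\mu\Big(2\omega-\frac\mu{g^2}\Big).
\]
The function $\mu/g^2$ tends to $\frac12$ at $r=0$ and exceeds $\frac12$ somewhere. By Sard's theorem it attains a regular value $2\omega>\frac12$. Let $r_1$ be the first point where it does. Then $\mathcal W>0$ on $(0,r_1)$, with a simple zero at $r_1$ and a double zero at $0$. The solution with $\phi(0)=r_1$ and $\phi'(0)=0$ satisfies $\phi'^2=\mathcal W(\phi)$ and decays exponentially with all its derivatives. All derivatives of $\chi$ are bounded. So $z(t)$ is Schwartz and $\|z(t)\|_\infty=r_1$.

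If $K(Q)>0$, then $\mu/g^2=\frac12+\frac18K(Q)r^2+O(r^4)$. We may take $r_1$ arbitrarily small, and then $\mathcal W\sim r^2(r_1^2-r^2)$ on $(0,r_1)$. Hence
\[
\|z_0\|_{H^1}^2\lesssim\int\phi^2dx=2\int_0^{r_1}r^2\mathcal W^{-\frac12}dr\lesssim r_1 .\qedhere
\]
\end{proof}

\end{document}
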